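\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\cm}{cm}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Bulk-deformed potentials for Lagrangian tori]{Bulk-deformed potentials for Lagrangian tori, ordinary descendants and periods}
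\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a big quantum period theorem for every Lagrangian torus in a closed symplectic four-manifold: the period of the bulk-deformed potential is the generating function of ordinary descendant Gromov--Witten invariants. The theorem holds in all dimensions under a positivity condition, which cannot be dropped, and for monotone tori it extends to all oscillatory integrals. Its tropical form holds for products of projective spaces and for all toric Fano manifolds of dimension at most three, and has a counterexample in every higher dimension.
\end{abstract}

\maketitle

\section{Introduction}

Mirror symmetry attaches to a Fano manifold $X$ a Landau--Ginzburg potential, which should count Maslov index two discs bounded by a Lagrangian torus $L\subset X$. Cho--Oh \cite{CO} computed this count for toric fibers, and Fukaya--Oh--Ohta--Ono \cite{FOOO2} deformed it by asking the discs to meet cycles in $X$. The periods of the potential are expected to be Gromov--Witten invariants. For the undeformed potential of a monotone torus and its compact period, this is a theorem of Tonkonog \cite{T}.

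Less is known about the deformed potential. Gross \cite{G} showed that for $\PP^2$ the oscillatory integrals of a tropical potential with point constraints give the big $J$-function. Hong--Lin--Zhao \cite{HLZ} treated moment fibers of toric Fano surfaces. They matched the holomorphic and tropical potentials in the tropical limit, and expressed the compact period through \emph{logarithmic} descendant invariants.

In this paper we remove the toric, Fano and monotonicity assumptions in complex dimension two, obtain \emph{ordinary} invariants, and extend the result to higher dimensions.

Let $(X,\omega)$ be a closed connected symplectic manifold of dimension $2n\ge4$. We assume that it is semipositive, which is automatic if $n\le3$ or if $X$ is monotone. Let $L$ be a Lagrangian torus with a spin structure, and let $Z_1,\dots,Z_k$ be cycles in $X\setminus L$ of codimensions $2\nu_i+2\ge4$. The \emph{generalized Maslov index} of $\beta\in H_2(X,L)$ and $I\subset\{1,\dots,k\}$ is
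\[
\mu'(\beta,I)=\mu(\beta)-2\sum_{i\in I}\nu_i .
\]
We call a tame almost complex structure $J$ \emph{positive} for these cycles if
\begin{enumerate}
\item[(P1)] every nonconstant $J$-holomorphic sphere has $c_1>0$, and
\item[(P2)] every nonconstant stable $J$-holomorphic disc of class $\beta$ which meets $Z_i$ for all $i\in I$ has $\mu'(\beta,I)\ge2$.
\end{enumerate}
In this case the number $n_{\beta,I}$ of discs with $\mu'(\beta,I)=2$ through the $Z_i$, $i\in I$, and through a point of $L$ is well defined. The bulk-deformed potential is
\[
W_k=\sum_{\beta,I}n_{\beta,I}\,z^\beta t_I,\qquad t_I=\prod_{i\in I}t_i,\quad t_i^2=0 .
\]
We write $\CT$ for the sum of the terms of a series with $\partial\beta=0$. It is the normalized integral over the compact torus of the mirror.

\begin{theorem}\label{thm:period}
If $J$ is positive, then
\begin{equation}\label{eq:period}
\CT\big(e^{W_k/\hbar}\big)=1+\sum_{I}\sum_{m\ge2}\sum_{d\ne0}
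\big\langle (Z_i)_{i\in I},\psi^{m-2}\pt\big\rangle_{d}\;\hbar^{-m}z^dt_I ,
\end{equation}
where $d\in H_2(X)$ and the brackets are the ordinary genus zero descendant invariants of $X$.

If $n=2$ and the $Z_i$ are distinct points, then a generic $J$ is positive. Hence \eqref{eq:period} holds for every Lagrangian torus in every closed symplectic four-manifold.
\end{theorem}

We deduce this from a statement about all periods at once. Let $\star$ be the big quantum product at $\tau=\sum t_i[Z_i]$. Let $B$ denote either a class in $H^2(X,L)$, with $\partial_Bz^\beta=(B\cdot\beta)z^\beta$, or one of the $Z_j$, with $\partial_B=\partial/\partial t_j$. In the second case all identities are read modulo $t_j$.

\begin{theorem}\label{thm:flat}
Suppose that $J$ is positive and fix $E>0$. Modulo terms of area greater than $E$, there is a linear map $\alpha\mapsto f_\alpha$ from $H^{even}(X)$ to Laurent polynomials in $z$, depending on $t$ but not on $\hbar$, with the following properties. We have $f_1=1$, and for all $\alpha$ and $B$ there is a vector field $V$ on the mirror torus with
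\begin{equation}\label{eq:flat}
(\hbar\partial_B+\partial_BW_k)f_\alpha-f_{B\star\alpha}=V(W_k)+\hbar\dv V .
\end{equation}
If $L$ is monotone, no truncation is needed.
\end{theorem}

So for a monotone torus every oscillatory integral of $W_k$ against the standard volume form solves the big quantum differential equation, with no change of the variables $t_i$ (Corollary \ref{cor:osc}). For $k=0$ positivity is automatic, and we obtain an extension of Tonkonog's theorem to noncompact cycles in every dimension.

For toric manifolds one would like \eqref{eq:period} to hold for the tropical potential $W_k^{trop}$ of $k$ generic points. We find the exact range of dimensions in which it always does.

\begin{theorem}\label{thm:toric}
Let $X$ be a toric Fano manifold of dimension $n$, and take points as constraints.
\begin{enumerate}
\item Suppose that $n\le3$ or that $X$ is a product of projective spaces. For generic points near the tropical limit, the standard complex structure is positive and $W_k=W_k^{trop}$. Hence Theorems \ref{thm:period} and \ref{thm:flat} hold for $W_k^{trop}$.
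\item For every $n\ge4$ there is an $X$ for which \eqref{eq:period} fails for $W_1^{trop}$.
\end{enumerate}
\end{theorem}

Positivity cannot be omitted from Theorem \ref{thm:period}. In Example \ref{ex:P3} the disc count in $\PP^3$ depends on the chosen point of $L$, and \eqref{eq:period} is false. One expects a corrected statement for arbitrary constraints, with a polyvector field in place of $W_k$. We do not prove one; see Remark \ref{rmk:first} for the first order.

The proof uses neither neck-stretching, as in \cite{T}, nor logarithmic invariants \cite{MR}, as in \cite{HLZ}. We count parametrized discs, and constrain the \emph{center of mass} of the boundary loop in $L=\R^n/\Z^n$ instead of one of its points. A disc bubble then moves the constraint along a straight circle, and the boundaries of our moduli spaces reproduce the twisted de Rham differential of $W_k$.

Moving an interior marked point along a ray to compare connections is a known device. It is used by Hugtenburg \cite{Hu} and Ganatra--Sheridan \cite{GS}, who show that the cyclic open--closed map respects connections, and it is close to the open WDVV equations of Solomon--Tukachinsky \cite{ST}. Smith \cite{Sm} relates quantum cohomology to the Jacobian ring of a monotone torus, which corresponds to $\hbar=0$. Algebraic versions of the small period theorem are due to Mandel \cite{Ma} and Johnston \cite{Jo}.

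\subsection*{Outline of the paper}
Section \ref{sec:prelim} defines $W_k$ and discusses positivity. Section \ref{sec:co} proves Theorem \ref{thm:flat}. Section \ref{sec:trop} proves Theorem \ref{thm:toric}, and Section \ref{sec:period} proves Theorem \ref{thm:period}.

\subsection*{Notations}
\begin{enumerate}
\item[$\bullet$] We identify $L$ with $\R^n/\Z^n$ and $H_1(L)$ with $\Z^n$. Monotone means that $\omega$ is a positive multiple of $\mu$ on $H_2(X,L)$.
\item[$\bullet$] A cycle is a smooth map to $X$ from a closed oriented manifold of even dimension. We write it as a submanifold and identify its class with the Poincar\'e dual.
\item[$\bullet$] $R_k=\C[t_1,\dots,t_k]/(t_i^2)$. The ring $\cR$ is spanned over $R_k$ by the $z^\beta$ with $\beta=0$ or $\omega(\beta)>0$, modulo those with $\omega(\beta)>E$. It is graded by $\deg z^\beta t_I=\mu'(\beta,I)$. For $d\in H_2(X)$, the monomial $z^d$ is that of the image of $d$ in $H_2(X,L)$.
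\item[$\bullet$] Put $\vartheta_jz^\beta=(\partial\beta)_jz^\beta$. A vector field is a sum $V=\sum_{j=1}^n g_j\vartheta_j$ with $g_j\in\cR[\hbar]$, and $\dv V=\sum_j\vartheta_jg_j$.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\subsection{Discs and orientations}
We fix $E$ and only consider curves of area at most $E$. Stable discs may have constant disc components, so a sphere meeting $L$ gives a stable disc. By Gromov compactness, positivity up to area $E$ is preserved by small perturbations of $J$ and of the cycles.

We use the standard transversality and gluing theory of simple curves \cite{MS,BC,FOOO}, together with the following theorem of Lazzarini \cite{La}. For every nonconstant holomorphic disc $u$ there are simple discs $v_j$ with boundary on $L$ and integers $m_j\ge1$ such that $[u]=\sum m_j[v_j]$, and the image of $u$ is the union of their images. If there is one $v_j$ and $m_j=1$, then $u$ is simple.

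The spin structure orients the spaces of parametrized discs, compatibly with gluing \cite[Chapter 8]{FOOO}. We use this in the following form. Parametrize a disc by the upper half-plane $\mathbb H$, and fix the image of $\infty$. The space of such maps is oriented and has even dimension. When such a disc is glued to another one, the orientation of the result is the product orientation. We orient the reparametrization group $\xi\mapsto a\xi+b$ by the complex orientation of the position of an interior point. This determines the sign of a rigid disc through a point of $L$. For a toric fiber with its standard spin structure, the basic discs have sign $+1$ \cite{Cho}.

\subsection{The bulk-deformed potential}
Suppose that $\mu'(\beta,I)=2$. Let $\overline{\mathcal M}(\beta,I)$ be the space of stable discs of class $\beta$ with one boundary marked point, and with interior marked points mapped to $Z_i$ for $i\in I$.

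\begin{lemma}\label{lem:W}
After a small generic perturbation of a positive $J$ and of the cycles, the boundary evaluation $\overline{\mathcal M}(\beta,I)\to L$ defines an $n$-dimensional pseudocycle. Its degree $n_{\beta,I}$ is independent of the perturbation.
\end{lemma}

\begin{proof}
Split an element at its boundary nodes, apply Lazzarini's theorem to the disc components, and distribute the sphere trees and the indices $i\in I$ among the pieces. Each nonconstant piece has $\mu\ge2$ and $\mu'\ge2$. So there is only one, and it has multiplicity one. By stability there is one disc component, and it is simple or constant.

Suppose that a sphere is multiply covered, or that the image of one nonconstant component lies in that of another. Passing to the underlying sphere, or deleting the redundant component, gives a stable disc with smaller Maslov index which meets the same $Z_i$. This contradicts (P2).

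Thus all elements are simple, and generically all strata are regular. The top stratum has dimension $n$, and the others have dimension at most $n-2$. The same argument along a short generic path gives independence.
\end{proof}

\begin{prop}\label{prop:positive}
Positivity holds in each of the following cases.
\begin{enumerate}
\item $L$ is monotone, $k=0$, and $J$ is arbitrary.
\item $n=2$, the $Z_i$ are distinct points, and $J$ is generic.
\item $X$ is a toric Fano surface with its standard complex structure, $L$ is a moment fiber, and the $Z_i$ are generic points.
\end{enumerate}
\end{prop}

\begin{proof}
Case (1) is clear, since $\mu$ is even. In case (2), simple discs through $l\ge0$ of the points form a manifold of dimension $\mu-1-2l$, and simple spheres form one of dimension $2c_1-2-2l$. So such a disc has $\mu-2l\ge2$, and such a sphere has $2c_1-2l\ge2$. Now decompose a stable disc into simple pieces and add these inequalities.

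In case (3), all discs are regular \cite{CO}, and so are all spheres meeting the open orbit. Sard's theorem gives the same inequalities for them. The other spheres miss the points and have $c_1>0$.
\end{proof}

\subsection{A first-order potential for $\PP^3$}

\begin{example}\label{ex:P3}
Let $L=\{|w_1|=|w_2|=|w_3|=1\}\subset\C^3\subset\PP^3$. Put $w_0=1$, and let $\beta_i$ be the basic class meeting $\{w_i=0\}$. For small $\epsilon>0$ consider the null-homologous two-sphere
\[
Z=\{(\tfrac12,s,w_3): s\in\R,\ (s-1)^2+|w_3-1|^2=\epsilon^2\}.
\]
We count stable discs with $\mu=4$ through $Z$ and through $x=(1,-1,1)$.

On a disc of class $\beta_i+\beta_j$, the ratios of the homogeneous coordinates with indices other than $i,j$ are constant. The only ratio that can take the same value at $x$ and on $Z$ is $w_3/w_0$. So the class is $\beta_1+\beta_2$ and $w_3=1$. Evaluation at an interior point identifies the smooth discs of this class through $x$ with the bidisc $\{|w_1|,|w_2|<1,\ w_3=1\}$, and the broken ones map to its boundary. The closed bidisc meets $Z$ once, transversally, at an interior point.

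The count is therefore $W_0\pm t_1z^{\beta_1+\beta_2}$. Its period contains $\pm t_1z^{\beta_0+\beta_1+\beta_2+\beta_3}\hbar^{-3}$, although $[Z]=0$. For $x=(1,-1,\sqrt{-1})$ the count is $W_0$. Both counts persist under small perturbations of all the data.
\end{example}

\section{Centered discs and the closed--open map}\label{sec:co}

Throughout this section $J$ and the $Z_i$ are as in Lemma \ref{lem:W}. We write $W=W_k$ and $\nabla_B=\hbar\partial_B+\partial_BW$.

\subsection{Polyhedral cochains}
A \emph{polyhedral $p$-chain} is a current on $L$ which is a linear combination of images of oriented $p$-simplices in $\R^n$ with rational vertices. These chains form the direct limit of the simplicial complexes of rational triangulations, so they compute $H_*(L;\C)$. Let $C^p$ be the dual space.

Write $P*P'$ for the push-forward of $P\times P'$ under addition. For $\gamma\in\Z^n$, let $S_\gamma$ be the closed chain $s\mapsto s\gamma$, $0\le s\le1$. Define
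\[
(\delta\varphi)(P)=(-1)^{\dim P+1}\varphi(\partial P),\qquad
(\iota_\gamma\varphi)(P)=\varphi(P*S_\gamma).
\]
These operators anticommute, and $\iota_{-\gamma}=-\iota_\gamma$. The operator $\iota_\gamma$ is not additive in $\gamma$. However, a shear of the two-torus shows that $\iota_\gamma\iota_{\gamma+\gamma'}=\iota_\gamma\iota_{\gamma'}$. Hence $K=C^*\otimes\cR[\hbar]$, with $\deg\hbar=2$, is a complex with differential
\[
\dd=\delta+\iota_W+\hbar\iota_\partial,\qquad
\iota_W=\sum n_{\beta,I}z^\beta t_I\,\iota_{\partial\beta},\qquad
\iota_\partial(\varphi z^\beta)=(\iota_{\partial\beta}\varphi)z^\beta .
\]

The constant differential forms on $L$ span a subcomplex $K_c$ on which $\delta=0$. Identify $dx_j$ with $\vartheta_j$. If $\Xi\in K_c$ has one-form part $V$, then
\begin{equation}\label{eq:zeroform}
\text{the zero-form part of }\dd\Xi\text{ is }V(W)+\hbar\dv V .
\end{equation}

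Call a cochain \emph{$\gamma$-basic} if it factors through push-forward to the torus $L/\R\gamma$. Let $K_b\subset K$ consist of the elements without $\hbar$ in which the coefficient of each $z^\beta$ is $\partial\beta$-basic.

\begin{lemma}\label{lem:alg}
\begin{enumerate}
\item $K_b$ is a subcomplex, and $\nabla_B\dd\eta=\dd\nabla_B\eta$ for $\eta\in K_b$.
\item The inclusions $K_c\subset K$ and $K_c\cap K_b\subset K_b$ are quasi-isomorphisms.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\varphi$ is $\gamma$-basic, then $\iota_\gamma\varphi=0$ and $\iota_{\gamma'}\varphi=\iota_{\gamma+\gamma'}\varphi$. The last cochain is $(\gamma+\gamma')$-basic, because $P*S_{\gamma+\gamma'}$ depends only on the push-forward of $P$ to $L/\R(\gamma+\gamma')$. So $K_b$ is a subcomplex.

For $\eta\in K_b$ the same identities give $\iota_\partial\partial_B\eta=0$ and $\iota_\partial(\partial_BW\cdot\eta)=\iota_{\partial_BW}\eta$. Therefore both $\nabla_B\dd\eta$ and $\dd\nabla_B\eta$ equal
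\[
\hbar(\delta+\iota_W)\partial_B\eta+\hbar\,\iota_{\partial_BW}\eta+\partial_BW\,(\delta+\iota_W)\eta .
\]

For (2), both quotient complexes are acyclic for $\delta$, since constant forms compute the cohomology of a torus. The operator $\dd-\delta$ lowers $p$. So the component of largest $p$ of a $\dd$-cocycle in the quotient is $\delta$-closed, and we can remove it by subtracting a $\dd$-coboundary. This process stops because $0\le p\le n$.
\end{proof}

\subsection{Moduli spaces of centered discs}
Choose a family $J_r$, $0\le r\le1$, which is $C^\infty$-close to $J$ and equal to $J$ unless $\frac13<r<\frac23$. A \emph{centered disc} is a map $w$ from the unit disc to $X$, with boundary on $L$, which is $J_{|\xi|}$-holomorphic at each point $\xi$. We do not divide by any automorphisms. By Gromov compactness we may assume that (P1) holds for all $J_r$ and that (P2) holds for centered discs.

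Let $\ell\colon[0,1]\to\R^n$ be a lift of $s\mapsto w(e^{2\pi is})$. The \emph{center of mass} of $w$ is
\[
\cm(w)=\int_0^1\ell(s)\,ds\in L .
\]
The circle $\R/\Z$ acts on centered discs by $w^\rho(\xi)=w(e^{2\pi i\rho}\xi)$. If $w$ has class $\beta$, then
\begin{equation}\label{eq:rotate}
\cm(w^\rho)=\cm(w)+\rho\,\partial\beta .
\end{equation}

A nonconstant $w$ has a finite stabilizer, say of order $g$. Then $w(\xi)=\bar w(\xi^g)$, where $\bar w$ is a centered disc for the family $J_{r^{1/g}}$ and has trivial stabilizer. We have $\cm(w)=\cm(\bar w)+\frac{g-1}2[\partial\bar w]$. If $g>1$, then $\mu(\bar w)\le\mu(w)-2$.

The next lemma follows an argument of Floer--Hofer--Salamon \cite{FHS}.

\begin{lemma}\label{lem:inj}
Let $w$ be a centered disc with trivial stabilizer. Every annulus $\{r_1<|\xi|<r_2\}$ contains an open set of points $\xi$ such that $dw(\xi)\ne0$ and $w(\xi')\ne w(\xi)$ whenever $|\xi'|=|\xi|$ and $\xi'\ne\xi$.
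\end{lemma}

\begin{proof}
Critical points are isolated, so we may assume that the annulus contains none. The set of $\xi$ which have a partner $\xi'$ is then closed. Suppose that it is the whole annulus. By Baire's theorem there are disjoint open discs $U,U'$ such that $w|_{U'}$ is an embedding and every $\xi\in U$ has a partner in $U'$.

The map $h=(w|_{U'})^{-1}\circ w\colon U\to U'$ satisfies $|h(\xi)|=|\xi|$. As the equation depends only on the radius, $h$ is holomorphic, so it is a nontrivial rotation. By unique continuation this rotation stabilizes $w$, which is a contradiction.
\end{proof}

Represent a basis of $H^{even}(X;\Q)$ by generic cycles, one of which is $X$ itself. Represent a basis of $H^2(X,L;\Q)$ by generic codimension two cycles in $X\setminus L$. From now on $B$ is one of the latter cycles or one of the $Z_j$.

For a basis cycle $A$, let $Y_{d,I}=Y_{d,I}(A,B)$ be the pseudocycle swept out by a free marked point on $J$-holomorphic spheres of class $d$ through $A$, $B$ and $(Z_i)_{i\in I}$. Here $Y_{0,\emptyset}=A\cap B$, and the other terms with $d=0$ are absent. By \cite[Chapters 7 and 11]{MS},
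\begin{equation}\label{eq:product}
B\star A=\sum_{d,I}z^dt_I\,[Y_{d,I}] .
\end{equation}
Homologous pseudocycles are bordant \cite{Z}. So we may choose a bordism from a multiple of each $Y_{d,I}$ to a combination of basis cycles. We put it in general position by moving it with a generic isotopy and attaching the traces of its ends.

Let $A$ be any of these cycles, pseudocycles or bordisms, and let $a$ be its codimension. We use two moduli spaces.
\begin{enumerate}
\item[$\bullet$] $\cN_A(\beta,I)$ consists of a centered disc $w$ of class $\beta$, constant or with trivial stabilizer, such that $w(0)\in A$, together with distinct nonzero interior points $(\xi_i)_{i\in I}$ such that $w(\xi_i)\in Z_i$. Its dimension is $n+\mu'(\beta,I)-a$.
\item[$\bullet$] For a basis cycle $A$, the space $\cN_{A,B}(\beta,I)$ has in addition a \emph{real} marked point $\zeta\in(0,1)$ with $w(\zeta)\in B$.
\end{enumerate}
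An index $i$ which already enters $A$ or $B$ is never allowed in $I$. The corresponding terms vanish in all formulas below.

Consider now configurations made of a centered disc and trees of $J_{|\xi|}$-holomorphic spheres attached at interior points $\xi$. Call one \emph{reduced} if the disc is constant or has trivial stabilizer, the nonconstant spheres are simple, and spheres attached at the same radius, or both outside $\frac13<r<\frac23$, have different images.

Take $\xi$ as in Lemma \ref{lem:inj}, on a circle in $\frac13<r<\frac23$ without marked points or nodes. A variation of $J_r$ supported near $(|\xi|,w(\xi))$ changes the equation of $w$ only near $\xi$, and does not affect the spheres. So the usual argument \cite[Sections 3.2, 3.4 and 6.7]{MS} gives the following for a generic family.

Every stratum of reduced configurations with the above constraints is a manifold of the expected dimension, for each of the families $J_{r^{1/g}}$. Moreover, evaluation at a variable boundary point of the disc is transverse to the strata in Lemma \ref{lem:W}. Constant discs are regular, and for them the transversality comes from the genericity of the spheres and the cycles.

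Finally we choose $x_0\in L$. For $M=\cN_A(\beta,I)$ or $\cN_{A,B}(\beta,I)$ and a rational simplex $P$, put
\[
M(P)=\{(y,m)\in P\times M: y+\cm(m)=x_0\}.
\]
There are countably many strata and rational simplices. By Sard's theorem we may take $x_0$ to be a regular value for all equations of this kind, including those in the next lemma.

\begin{lemma}\label{lem:ends}
Let $e=\dim P+\dim M-n$. If $e=0$, then $M(P)$ is finite. If $e=1$, it is a one-manifold with boundary over $\partial P$ and over $\partial A$. It has finitely many ends, one for each of the following configurations.
\begin{enumerate}
\item[(a)] An element $m$ of the space of the same kind as $M$ for $(\beta-\beta',I\setminus I')$, and a disc counted by $n_{\beta',I'}$ attached at $e^{2\pi i\theta}$, with $y+\cm(m)-\theta\,\partial\beta'=x_0$.
\item[(b)] For $M=\cN_{A,B}$, an element $m\in\cN_A$ with $y+\cm(m)=x_0$, and a disc attached at $1$ which has an interior point on $B$ and is counted by $\partial_BW$.
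\item[(c)] For $M=\cN_{A,B}$, an element $m\in\cN_{Y_{d,I'}}(\beta-d,I\setminus I')$ with $y+\cm(m)=x_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
A Gromov limit of points of $M(P)$ consists of a centered disc $w$, sphere trees at interior points, and stable $J$-holomorphic discs $v_j$ attached at points $e^{2\pi i\theta_j}$. The $v_j$ are nonconstant, since $B$ and the $Z_i$ miss $L$.

The lifted boundary loops are uniformly bounded. They converge almost everywhere to a lift of the boundary of $w$ with a jump of $[\partial v_j]$ at $\theta_j$. Hence the centers of mass converge to
\[
\cm(w)-\sum_j\theta_j[\partial v_j]\in L .
\]
This depends on $v_j$ only through its homology class. We may therefore delete the $v_j$ and keep the $\theta_j$ as parameters. We count the effect of each degeneration on the expected dimension.

Deleting a disc $v_j$ which does not carry $\zeta$ lowers it by $\mu'(v_j)-1$. If $v_j$ carries $\zeta$, then $\theta_j=0$ and the constraint $B$ disappears. The drop is again $\mu'(v_j)-1$, provided that $B$ is included in $\mu'(v_j)$ when it is one of the $Z_i$. By (P2) the drop is at least one, with equality only when $\mu'(v_j)=2$.

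Each interior node lowers the dimension by two, except that the degeneration $\zeta\to0$ lowers it by one. Reaching the limit set of $A$ lowers it by two, and reaching $\partial P$ or $\partial A$ lowers it by one.

If the remaining configuration is not reduced, we reduce it. We replace $w$ by $\bar w$ and multiply covered spheres by simple ones. We delete repeated spheres, keeping first the copies in the tree at $0$ and then those in the tree carrying $\zeta$. This preserves the form of all constraints: $\zeta^g$ is real, and $P$ is translated by a rational vector. Each step lowers the Maslov index by at least two.

The reduced strata are regular. So for $e=0$ there is no degeneration, and for $e=1$ there is at most one, of codimension one. These are the ones listed. In (a) and (b), transversality shows that the attaching point is a regular value of the pseudocycle of Lemma \ref{lem:W} and lies outside its limit set. Thus the attached disc is smooth and regular.

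Conversely, every listed configuration is regular and is the limit of exactly one end. For (a) and (b) this is gluing at a boundary node \cite{BC,FOOO}. For (c), interior gluing \cite[Chapter 10]{MS} gives one solution for each small $\zeta\in\C^*$, and we keep those with $\zeta>0$.
\end{proof}

\subsection{The relations}
Define $\langle M\rangle\in C^{n-\dim M}$ by letting $\langle M\rangle(P)$ be the signed count of $M(P)$, using the product orientation of $P\times M$. There are no solutions over rational polyhedra of smaller dimension, so this depends only on the current $P$. Our signs are chosen so that
\begin{equation}\label{eq:stokes}
\delta\langle M\rangle=\langle\partial M\rangle,\qquad
\iota_\gamma\langle M\rangle=\langle S_\gamma\times M\rangle .
\end{equation}
Here $\partial M$ stands for the boundary over $\partial A$ together with the ends in Lemma \ref{lem:ends}. The space $S_\gamma\times M$ maps to $L$ by $(s,m)\mapsto s\gamma+\cm(m)$.

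Let $\widehat\cN$ be defined like $\cN_{A,B}$, but with $\zeta$ anywhere in the punctured disc, carrying its complex orientation. Rotation gives a diffeomorphism $\R/\Z\times\cN_{A,B}\to\widehat\cN$. We orient $\cN_{A,B}$ so that it preserves orientation. Put
\[
\varphi_A=\sum_{\beta,I}\langle\cN_A(\beta,I)\rangle z^\beta t_I,\qquad
\chi_{A,B}=\sum_{\beta,I}\langle\cN_{A,B}(\beta,I)\rangle z^\beta t_I .
\]
The element $\varphi_A\in K$ has degree $a$.

\begin{prop}\label{prop:rel}
\begin{enumerate}
\item $\varphi_A\in K_b$ and $\dd\varphi_A=\varphi_{\partial A}$.
\item $\varphi_X=1$.
\item $\dd\chi_{A,B}=\nabla_B\varphi_A-\sum_{d,I}z^dt_I\,\varphi_{Y_{d,I}}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $\gamma=\partial\beta\ne0$, and split $L=(L/\R\gamma)\times\R/\Z$ with $\gamma$ along the last factor. Let $M_0\subset\cN_A(\beta,I)$ be the hypersurface on which the last coordinate of $\cm$ vanishes. By \eqref{eq:rotate} we can rotate each solution into $M_0$. This identifies the solutions of $y+\cm(m)=x_0$ with the solutions in $P\times M_0$ of the projected equation in $L/\R\gamma$, up to one overall sign. So the count depends only on the push-forward of $P$, and $\varphi_A\in K_b$. In particular $\iota_\partial\varphi_A=0$.

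Near an end of type (a), let $re^{2\pi i\theta}$ be the position of the bubble. The moduli space is oriented by $dr\wedge d\theta$ followed by the orientation at $m$, multiplied by the sign of the bubble. The coordinate $r$ increases towards the end, and $\theta$ enters $\cm$ as $-\theta\,\partial\beta'$. So these ends contribute $-\iota_W\varphi_A$ to $\delta\varphi_A$, which proves (1).

(2) Only pairs with $\mu'(\beta,I)\le0$ contribute to $\varphi_X$. By (P2) the discs are constant, and they form a copy of $L$.

(3) By \eqref{eq:rotate} and \eqref{eq:stokes}, the coefficients of $\iota_\partial\chi_{A,B}$ are the cochains $\langle\widehat\cN\rangle$. If $B=Z_j$, then $\widehat\cN=\cN_A(\beta,I\cup\{j\})$. If $B$ has codimension two, each disc is counted $B\cdot\beta$ times. In both cases
\[
\iota_\partial\chi_{A,B}=\partial_B\varphi_A .
\]

Rotation by $\rho$ sends $\zeta$ to $e^{-2\pi i\rho}\zeta$, so the complex orientation of the $\zeta$-plane is $d\rho\wedge d|\zeta|$. Hence $\cN_{A,B}$ is oriented by $d\zeta$ followed by the orientation of the fiber over $\zeta$. The ends (b), where $\zeta\to1$ is the position of the bubble, therefore count positively. The ends (c), where $\zeta\to0$, count negatively. The ends (a) count as in (1). This gives
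\[
\delta\chi_{A,B}=\partial_BW\cdot\varphi_A-\sum_{d,I}z^dt_I\,\varphi_{Y_{d,I}}-\iota_W\chi_{A,B}.
\]
Combining the two displayed identities proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
For each basis cycle $A$, the element $\varphi_A$ is a cocycle in $K_b$. By Lemma \ref{lem:alg}(2) we can write
\[
\varphi_A=F_A+\dd\eta_A,\qquad F_A\in K_c\cap K_b,\quad\eta_A\in K_b,
\]
with all terms homogeneous. We take $F_X=1$, and extend $F$ linearly over the $z^dt_I$.

Apply Proposition \ref{prop:rel}(1) to the chosen bordisms. By \eqref{eq:product}, the sum $\sum z^dt_I\varphi_{Y_{d,I}}$ is cohomologous to $F_{B\star A}$. By Lemma \ref{lem:alg}(1), $\nabla_B\varphi_A-\nabla_BF_A$ is exact. So Proposition \ref{prop:rel}(3) shows that $\nabla_BF_A-F_{B\star A}\in K_c$ is exact in $K$. By Lemma \ref{lem:alg}(2) it is exact in $K_c$.

Let $f_A$ be the zero-form part of $F_A$. Then \eqref{eq:zeroform} gives \eqref{eq:flat}. Note that $f_\alpha$ is homogeneous of degree $\deg\alpha$.

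If $L$ is monotone, homogeneity bounds the Maslov index, and hence the area, of every class that occurs. For large $E$ nothing is truncated.
\end{proof}

\section{Tropical-holomorphic correspondence}\label{sec:trop}

Let $X$ be a toric Fano manifold with lattice $N\cong\Z^n$, primitive ray generators $v_\rho$ and open orbit $T=N\otimes\C^*$. Let $\Log=-\log|\cdot|\colon T\to N_\R$. After a translation we may assume that $L=\Log^{-1}(0)$, and we choose a toric form for which $L$ is monotone. We use the standard complex structure and spin structure. The basic classes $\beta_\rho$ form a basis of $H_2(X,L)$. The constraints are points $q_i\in T$, so $\nu_i=n-1$.

\subsection{Tropical discs}
Let $\beta=\sum b_\rho\beta_\rho$ with $b_\rho\ge0$, and put $|\beta|=\sum b_\rho$. Fix a set of $|\beta|$ labels $a$ with vectors $v_a$, of which $b_\rho$ are equal to $v_\rho$.

A \emph{type} $G$ is a tree with a univalent root and trivalent inner vertices, whose unbounded leaves are indexed by the labels $a$ and by the $i\in I$. It has $|\beta|+|I|-1$ bounded edges. For a bounded edge $e$, write $e\prec j$ if $e$ lies between the root and the leaf $j$. Put $v_e=\sum_{a:\,e\prec a}v_a$. Edge lengths $l_e\ge0$ define a tropical disc ending at $0$, whose marked points are given by the linear map
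\[
\ev_G(l)=\Big(\sum_{e\prec i}l_ev_e\Big)_{i\in I}\in N_\R^I .
\]

Choose $p_1,\dots,p_k\in N_\R$ outside finitely many cones of positive codimension, so that the following holds whenever $\mu'(\beta,I)\le2$. If $p_I=(p_i)_{i\in I}$ equals $\ev_G(l)$ with $l\ge0$, then $\ev_G$ is invertible and all $l_e>0$. In that case $\mu'(\beta,I)=2$, and we say that $G$ \emph{contributes}. Define
\[
W_k^{trop}=\sum_{\mu'(\beta,I)=2}\ \frac{z^\beta t_I}{\prod_\rho b_\rho!}\sum_{G\text{ contributes}}|\det\ev_G| .
\]
For $n=2$ the determinant is Mikhalkin's multiplicity \cite{GM}, and this is the potential of \cite{G,HLZ}.

\subsection{The correspondence}

\begin{prop}\label{prop:smooth}
Suppose that $|\Log q_i-Rp_i|\le2$ for all $i$, where $R$ is sufficiently large. Then no smooth nonconstant disc through $(q_i)_{i\in I}$ has $\mu'\le0$. For generic $q$ and $x\in L$, the signed count of smooth discs with $\mu'=2$ through $x$ is $W_k^{trop}$.
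\end{prop}

\begin{proof}
By \cite{CO}, the discs of class $\beta$ with $w(\infty)=x$ are regular and have the form
\[
w(\xi)=x\prod_a\Big(\frac{\xi-y_a}{\xi-\bar y_a}\Big)^{v_a},\qquad y_a\in\mathbb H .
\]
Their space is connected and contains discs glued from basic ones. So it carries the complex orientation in the $y_a$.

Put $g(\xi,\xi')=-\log|(\xi-\xi')/(\xi-\bar\xi')|$. Then $e^{-g}$ is a metric on $\mathbb H$, bounded by $1$, and
\[
\Log w(\xi_i)=\sum_ag(\xi_i,y_a)\,v_a .
\]
Suppose first that the points $\xi_i,y_a$ are distinct. On this finite set, replace $e^{-g}$ by the largest ultrametric below it. This changes $g$ by at most $\log(|\beta|+|I|)$. The ultrametric defines a type $G$ and lengths $l_e\ge0$, such that the new value of $g$ is the length of the common part of the paths from the root to two leaves. So the equations $w(\xi_i)=q_i$ imply
\[
Rp_I=\ev_G(l)+O(1),
\]
with a bound that depends only on $\beta$ and $I$.

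The cones $\ev_G(\{l\ge0\})$ are closed and finite in number. Hence, for large $R$ and $\mu'\le2$, the type $G$ contributes and $l=R\ev_G^{-1}(p_I)+O(1)$. Applying this to nearby configurations shows that solutions with coinciding points do not occur. This proves the first claim.

Fix a contributing $G$. To each inner vertex $U$ assign a leaf beyond it, namely the leaf assigned to one of its two children; a leaf is assigned to itself. Let $\delta_U\in\C$ be the difference of the two points of $\mathbb H$ assigned to the children of $U$. Use the reparametrization group to place the point assigned to the first inner vertex at $\sqrt{-1}$, and put $\delta_{\rm root}=2\sqrt{-1}$. For an edge $e$ from $U'$ to $U$, put $\sigma_e=\delta_U/\delta_{U'}$.

The $\sigma_e$ are holomorphic coordinates in the remaining points, and $-\log|\sigma_e|=l_e+O(1)$. When they are small,
\[
\frac{\xi_i-y_a}{\xi_i-\bar y_a}=\pm\big(1+O(\max|\sigma_e|)\big)\prod_{e\prec i,\ e\prec a}\sigma_e .
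\]
So the equations become
\[
q_i=x\,s_i\,\big(1+O(e^{-\epsilon R})\big)\prod_{e\prec i}\sigma_e^{v_e}\qquad(i\in I),
\]
where $\epsilon>0$ and the $s_i\in T$ are constant points of order at most two.

Consider the compact region in which $-\log|\sigma|$ is within a large fixed distance of $R\ev_G^{-1}(p_I)$. It contains all solutions of type $G$. The homotopy which removes the error term has no solutions on its boundary. The resulting monomial system has $|\det\ev_G|$ solutions, all of them positive. The regions for different $G$ are disjoint, and forgetting the labels divides the count by $\prod b_\rho!$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:toric}(1)]
Take generic $q_i$ with $|\Log q_i-Rp_i|\le1$. Condition (P1) holds because $X$ is Fano. It suffices to prove (P2), and to show that every stable disc with $\mu'=2$ through a generic $x$ is smooth. Such discs are regular, so their count is unchanged by the perturbation in Lemma \ref{lem:W}.

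Suppose that $X$ is a product of projective spaces. All disc and sphere components are regular. Evaluation at any one point of a sphere is a submersion by homogeneity. Evaluation at a boundary point of a disc is a submersion by the torus action. So all stable discs are regular, and they are limits of smooth ones. Proposition \ref{prop:smooth} now gives (P2). For $\mu'=2$ the nodal strata have dimension less than $n+2n|I|$, so they miss a generic $(x,q_I)$.

Suppose that $n\le3$. Assign each constraint to a nonconstant component through it. A nonconstant disc component contributes at least $2$ to $\mu'$ by Proposition \ref{prop:smooth}, and so does a sphere without constraints. Rational curves meeting $T$ are free. So one through $l\ge1$ generic points has
\[
c_1+n-3\ge(n-1)l .
\]
Its contribution $2c_1-2(n-1)l$ is therefore nonnegative. It vanishes only if $n=3$ and the sphere is one of finitely many simple curves through its points. Call such a sphere \emph{rigid}.

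Translating the points of a rigid sphere by an element of $T$ translates the sphere. A generic translate misses $L$, since $2+3<6$. It also misses any given disc with distinct $y_a$. Inside $T$ this follows from $2+2<6$, and outside $T$ the disc has only finitely many points, all in the open orbits of divisors. By Fubini's theorem, for generic $(x,q)$ no rigid sphere meets $L$, or a disc of Proposition \ref{prop:smooth} that uses other constraints.

A nonconstant stable disc contains a nonconstant disc component or a sphere meeting $L$. Either contributes at least $2$, which proves (P2).

Now let $\mu'=2$ and let the stable disc pass through $x$. If it has a nonconstant disc component, then all its spheres are rigid. One of them would meet that component, so there are none. Otherwise a sphere contributing exactly $2$ passes through $x$. Such spheres move in families of complex dimension at most $n-2$, so they sweep out a proper subvariety of $X$. As $L$ is Zariski dense, a generic $x$ avoids it.
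\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:toric}(2)]
Let $X=\PP(\mathcal O\oplus\mathcal O(3))$ over $\PP^{n-1}$, and let $D_0$ be the toric section with normal bundle $\mathcal O(-3)$. Let $h$ be the class of a line in $D_0$ and $f$ the class of a fiber. They generate the cone of curves, and $c_1(h)=n-3$, $c_1(f)=2$. So $X$ is Fano for $n\ge4$.

Put $d=h+2f$. Then $D_0\cdot d=-1$, so $z^d$ does not occur in $e^{W_1^{trop}/\hbar}$. We show that $\langle\pt,\pt\rangle_d=1$.

A stable map of class $d$ through general points $q_1,q_2$ projects onto the line joining their images. It therefore lies in the Hirzebruch surface $\mathbb F_3$ over this line. On that surface, every curve of class $h+2f$ consists of the negative section and two fibers. So the map is unique, with image $C=h\cup f_1\cup f_2$, where $q_i\in f_i$.

The bundle $N_{C/X}(-q_1-q_2)$ is an extension of $n-2$ line bundles of multidegree $(1,-1,-1)$ by one of multidegree $(-1,0,0)$. Each of these has no sections and has Euler characteristic zero. So $C$ is a regular isolated point and counts $+1$. The coefficients of $t_1z^d\hbar^{-2}$ on the two sides of \eqref{eq:period} are thus $0$ and $1$.
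\end{proof}

\subsection{Relation to other works}
Nishinou \cite{N} proved a correspondence between tropical and holomorphic discs in any dimension by toric degeneration. Proposition \ref{prop:smooth} is a version of his result that includes the signs needed here. Theorem \ref{thm:toric} also requires the control of sphere bubbles.

Losev--Lysov \cite{LL} relate tropical Gromov--Witten invariants of toric varieties to Landau--Ginzburg correlators. Theorem \ref{thm:toric}(2) shows that counts of torically transverse curves cannot in general be replaced by ordinary invariants, even for Fano manifolds.

\section{The big quantum period theorem}\label{sec:period}

The descendant invariants are those defined by the virtual class; see \cite[Chapter 10]{CK} for projective $X$ and \cite{Hi} in general. We use only the string and divisor equations, the topological recursion relation, and the agreement of primary invariants with the counts in \eqref{eq:product}.

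\subsection*{The proof of the big quantum period theorem}
The second assertion of Theorem \ref{thm:period} is Proposition \ref{prop:positive}(2). It suffices to prove \eqref{eq:period} modulo area greater than $E$, for every $E$. Define
\begin{align*}
\Pi(\alpha)&=\CT\big(e^{W_k/\hbar}f_\alpha\big),\\
S(\alpha)&=\int_X\alpha\cup\pt+\sum_I\sum_{d\ne0}\Big\langle\alpha,(Z_i)_{i\in I},\frac{\pt}{\hbar-\psi}\Big\rangle_d z^dt_I ,
\end{align*}
and extend both linearly over the $z^dt_I$. By the string equation, $S(1)$ is the right-hand side of \eqref{eq:period}. Since $f_1=1$, it is enough to show that $\Pi=S$.

A divergence has no constant term, so
\[
\CT\Big(e^{W_k/\hbar}\big(V(W_k)+\hbar\dv V\big)\Big)=\hbar\CT\dv\big(e^{W_k/\hbar}V\big)=0 .
\]
Apply Theorem \ref{thm:flat} to $B=[\omega]\in H^2(X,L;\R)$. It gives
\begin{equation}\label{eq:ode}
\hbar\,\partial_\omega\Pi(\alpha)=\Pi(\omega\star\alpha).
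\end{equation}
The topological recursion relation and the divisor equation, with $\omega\cup\pt=0$, show that $S$ satisfies the same equation.

The two functions agree in area zero. Indeed, $f_\alpha$ is homogeneous of degree $\deg\alpha$ and the $t_i$ have negative degree. So $f_\alpha$ has no term with $\beta=0$ when $\deg\alpha>0$.

Suppose that $\Delta=\Pi-S$ is nonzero. Let $\Delta_\beta z^\beta$ be a nonzero term of least area, so that $\omega(\beta)>0$. In area zero $\omega\star\alpha$ equals $\omega\cup\alpha$. Hence \eqref{eq:ode} gives
\[
\hbar\,\omega(\beta)\,\Delta_\beta(\alpha)=\Delta_\beta(\omega\cup\alpha)\qquad\text{for all }\alpha .
\]
Cup product with $\omega$ is nilpotent, so $\Delta_\beta=0$. This contradiction proves the theorem. \qed

\medskip
For the other periods, suppose that $L$ is monotone and $H_1(X;\Z)=0$. The $z^\beta$ are functions on $\mathrm{Hom}(H_2(X,L),\C^*)$. This space fibers over $\mathrm{Hom}(\ker\partial,\C^*)$, the space of the variables $z^d$. Each fiber is a torsor under $(\C^*)^n$, and so carries the volume form $\Omega=d\log z_1\wedge\dots\wedge d\log z_n$.

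\begin{cor}\label{cor:osc}
Suppose in addition that $J$ is positive. Let $\Gamma$ be a flat family of $n$-cycles in the fibers along which $e^{W_0/\hbar}$ decays rapidly, and put
\[
s_\Gamma(\alpha)=\int_\Gamma e^{W_k/\hbar}f_\alpha\,\Omega .
\]
Then $\hbar\,\partial_Bs_\Gamma(\alpha)=s_\Gamma(B\star\alpha)$ for all $B$ and $\alpha$. Thus $\int_\Gamma e^{W_k/\hbar}\Omega$ is the value at $1$ of a flat section of the dual quantum connection at $\tau=\sum t_i[Z_i]$.
\end{cor}

\begin{proof}
The $t_i$ are nilpotent, so the integrand is $e^{W_0/\hbar}\Omega$ times a Laurent polynomial. Differentiate under the integral sign and apply \eqref{eq:flat}. The remaining term is the integral of $\hbar\dv(e^{W_k/\hbar}V)\,\Omega$, which vanishes by Stokes' theorem.
\end{proof}

Together with Theorem \ref{thm:toric}(1), this extends the identification in \cite{G} of oscillatory integrals with components of the big $J$-function, in the direction of the point class. It now holds for all products of projective spaces and all toric Fano surfaces and threefolds.

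\begin{remark}\label{rmk:first}
Let $L$ be any monotone torus and let $\alpha$ be any even class of positive degree. Take $f_\alpha$ from Theorem \ref{thm:flat} with $k=0$, which needs no further hypothesis. The identity $\Pi=S$ shows that $W_0+tf_\alpha$, with $t^2=0$, satisfies \eqref{eq:period} for the bulk class $t\alpha$. So to first order, the failure in Example \ref{ex:P3} is repaired by constraining the center of mass instead of a boundary point.
\end{remark}

\end{document}
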